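# Parabolicity and Chebotarev density for convergent F-isocrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that when a convergent $F$-isocrystal on a smooth variety is restricted to an open set on which its Newton polygon is constant, its monodromy group shrinks exactly to the stabilizer of the slope filtration. No overconvergence is assumed. We deduce the Chebotarev density conjecture of Hartl and Pál for all convergent $F$-isocrystals, in every dimension. The main tool is a linear disjointness theorem for the Witt vectors of the absolute integral closure, which comes from the compatibility of trace maps with Frobenius. The method also applies to partially overconvergent $F$-isocrystals, and gives a new proof of D'Addezio's theorem.

## Introduction

This paper concerns the monodromy groups of convergent $F$-isocrystals. We have three goals.

- **(G1)** Recover an irreducible convergent $F$-isocrystal from the part of lowest slope of its restriction to a dense open set.
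- **(G2)** Compute the monodromy group of this restriction.
- **(G3)** Prove a Chebotarev density theorem for all convergent $F$-isocrystals over a finite field.

The other two goals rest on (G1). Its analogue for overconvergent $F$-isocrystals is Kedlaya's minimal slope conjecture [Ke22, Remark 5.14]. Tsuzuki proved that conjecture for curves and over finite fields [Ts23], Ambrosi and D'Addezio proved a special case independently [AD], and D'Addezio proved it in general [DA23].

The overconvergent analogue of (G2) is the parabolicity conjecture, which goes back to Crew [Cr92] and is the main theorem of [DA23]. See [DA26] for a recent survey. These results all require overconvergence along the whole boundary of a compactification. A convergent $F$-isocrystal on an open variety usually has no such extension, and then they do not apply.

For (G3), Hartl and Pál [HP] conjectured that the Frobenius classes attached to a set of points of density one are Zariski dense in the monodromy group. They also conjectured that for a set of positive upper density the closure contains a connected component. Working on curves, they proved the convergent case for direct sums of isoclinic objects and for semisimple objects with an overconvergent extension. Cadoret and Tamagawa have also studied Tannakian forms of Chebotarev's theorem. As far as we know, (G1), (G2) and (G3) were open for general convergent $F$-isocrystals, even on curves.

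We now state the results. Let $X$ be a smooth connected variety over a perfect field $k$ of characteristic $p$. Let $M$ be a convergent $F$-isocrystal on $X$ with coefficients in $\overline{\mathbb Q}_p$, and let $G$ be its monodromy group.

**Theorem 3.2.** *Let $U\subset X$ be a dense open set on which the Newton polygon of $M$ is constant. Then the monodromy group of $M|_U$ is the stabilizer in $G$ of the slope filtration.*

**Theorem 4.2.** *Suppose that $k$ is finite and $\dim X\ge 1$. Let $Z\subset G$ be closed and stable under conjugation. Then the set of closed points whose Frobenius class lies in $Z$ has a Dirichlet density. This density is the proportion of the connected components of $G$ that are contained in $Z$.*

Theorem 4.2 contains both conjectures of Hartl and Pál stated above. Both theorems come from Theorem 2.4, which says that passing from a subobject of $M|_U$ to the smallest subobject of $M$ containing it does not enlarge the part of lowest slope.

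To prove Theorem 2.4, we test a map on the eigenvectors of highest slope. This idea is due to de Jong [dJ98], who used it over a Laurent series field. We use it over an affine open set $\operatorname{Spec}R$ of any dimension. There the eigenvectors have coordinates in $W(R^+)$, where $R^+$ is the absolute integral closure. Duality for Frobenius provides enough linear forms on $W(R^+)$ to descend a linear relation to a lift of $R$. The passage from (G1) to (G2) by Chevalley's theorem is D'Addezio's [DA23]. The reduction of (G3) to direct sums of isoclinic objects follows Hartl and Pál [HP].

We mention two applications.

- The graded pieces of the slope filtration of a semisimple convergent $F$-isocrystal are semisimple (Corollary 3.4).
- A semisimple convergent $F$-isocrystal of rank $r$ is determined, among those of rank $r$, by its Frobenius traces on any set of upper density greater than $1-1/(2r^2)$ (Corollary 4.4). For overconvergent $F$-isocrystals and the set of all closed points, compare [Ab18, Appendix].

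The paper is organized as follows. In §1 we construct the linear forms on $W(R^+)$. In §2 we prove Theorem 2.4, which gives (G1). We treat (G2) in §3 and (G3) in §4. In §5 we give the version of (G2) for Crew's monodromy groups, which ignore the Frobenius structure, and we extend everything to partially overconvergent $F$-isocrystals.

### Notation

**0.1.** We fix a power $q=p^a$ and a perfect field $k\supset\mathbb F_q$. We put $\mathbb Q_q=W(\mathbb F_q)[1/p]$ and $K=W(k)[1/p]$.

For a perfect $\mathbb F_p$-algebra $C$, we write $\sigma$ for the $a$-th power of the Frobenius of $W(C)$. An element of $W(C)$ is uniquely a sum $\sum_{i\geq 0}p^i[x_i]$, and we call the $x_i$ its *digits*. If $C\subset C'$ are perfect, then $W(C)$ consists of the elements of $W(C')$ with digits in $C$. In particular $W(C)[1/p]\cap W(C')=W(C)$.

**0.2.** Throughout, $X$ is a smooth connected $k$-variety, and $\Omega$ is an algebraic closure of its function field. We write $F\text{-Isoc}(X)$ for the category of convergent isocrystals with a $q$-power Frobenius structure. It is Tannakian over $\mathbb Q_q$, and subobjects glue in the Zariski topology. General references are [Be] and [Ke22].

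Let $\operatorname{Spec}R\subset X$ be a nonempty affine open set. A *lift* of $R$ is a $p$-adically complete flat $W(k)$-algebra $A$ with $A/p=R$, together with a $\sigma$-linear lift $\varphi$ of $r\mapsto r^q$. Lifts exist, $A$ is a noetherian domain, and $\varphi$ is finite flat. The completed direct limit of $A$ along $\varphi$ is $W(R_{\rm perf})$. This gives a homomorphism
$$A\to W(R_{\rm perf})\subset W(\Omega)$$
which intertwines $\varphi$ and $\sigma$.

A *$\varphi$-module over $A$* is a finite projective $A[1/p]$-module with a $\varphi$-linear map $\Phi$ whose linearization is bijective. A *$\varphi$-submodule* is a submodule which is a direct summand as a module and is a $\varphi$-module under $\Phi$. An $F$-isocrystal on $\operatorname{Spec}R$ is a $\varphi$-module with a compatible integrable connection. Its subobjects are the $\varphi$-submodules stable under the connection.

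**0.3.** An $F$-isocrystal $M$ on a dense open subset of $X$ has a *generic fibre* $M_\Omega$. It is computed on any lift as $M\otimes_AW(\Omega)$, and we use the same notation for $\varphi$-modules. The functor $M\mapsto M_\Omega$ is exact and faithful, so inclusions between subobjects can be tested on generic fibres.

By the Dieudonné–Manin theorem, $M_\Omega$ is the direct sum of its isoclinic parts. The part of slope $c/b$, with $b>0$, is spanned by the solutions of $\Phi^bm=p^cm$. For $M\neq0$, we write $M^{\min}$ and $M^{\max}$ for the parts of $M_\Omega$ of lowest and highest slope.

**0.4.** The Newton polygon of $M$ is constant on some dense open set $U$. On such a set, $M$ has a unique increasing filtration by subobjects $S_{\le s}$ such that the graded piece $\operatorname{gr}_s$ is isoclinic of slope $s$ ([Ka]; [Ke22, Theorem 3.12 and Corollary 4.2]). Constancy of the Newton polygon passes to sums, duals, tensor products and subquotients, and the filtration is compatible with these operations.

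**0.5.** We write $\mathbf F(X)$ for $F\text{-Isoc}(X)\otimes_{\mathbb Q_q}\overline{\mathbb Q}_p$. An object is given by an object of $F\text{-Isoc}(X)$ with an action of a finite extension $L$ of $\mathbb Q_q$, and we allow $L$ to be enlarged. Its slopes and its slope filtration are those of the underlying object. We write $\langle M\rangle$ for the Tannakian subcategory generated by $M$.

## 1. Linear forms on the absolute integral closure

In this section $\operatorname{Spec}R\subset X$ is a nonempty affine open set, and $R^+$ is the integral closure of $R$ in $\Omega$. A *finite subalgebra* is an $R$-subalgebra of $R^+$ which is finite over $R$. Our aim is Theorem 1.5.

**1.1.** We use two known results.

**(HH)** The $R$-module $R^+$ is flat. Indeed, it is locally a big Cohen–Macaulay algebra, and $R$ is regular [HH, 5.15 and 6.7].

**(BB)** Let $B$ be an $F$-finite noetherian ring and $P$ a finite $B$-module. Let $\kappa\colon P\to P$ be additive, with $\kappa(b^px)=b\kappa(x)$. If $I$ is a submodule with $\kappa(I)\subset I$, then the chain $\kappa^e(I)$ is stationary. Moreover, the submodules with $\kappa(I)=I$ satisfy the descending chain condition [BB, Proposition 2.14 and Theorem 4.6].

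Let $\omega_R$ be the invertible module of differential forms of top degree, and let $\kappa\colon F_*\omega_R\to\omega_R$ be the Cartier operator. In étale coordinates, and for $0\le i_j\le p-1$, it sends $x_1^{i_1}\cdots x_d^{i_d}\,dx$ to $dx$ if every $i_j$ equals $p-1$, and to $0$ otherwise. Hence it induces an isomorphism
$$F_*\omega_R\xrightarrow{\ \sim\ }\operatorname{Hom}_R(F_*R,\omega_R).$$
This is the duality isomorphism for Frobenius; see [Ab14, Proposition 1.5] for its computation in coordinates. By adjunction, for every $R$-module $B$ we obtain a bijection
$$\operatorname{Hom}_R(B,\omega_R)\xrightarrow{\ \sim\ }\operatorname{Hom}_R(F_*B,\omega_R),\qquad u\mapsto\kappa\circ u.\tag{1.1.1}$$

For a finite subalgebra $B$, put $\omega_B=\operatorname{Hom}_R(B,\omega_R)$. Define $\kappa_B\colon\omega_B\to\omega_B$ by
$$\kappa_B(u)(b)=\kappa(u(b^p)).$$
Then $\kappa_B(b^pu)=b\kappa_B(u)$. For $B\subset B'$, the trace map $\omega_{B'}\to\omega_B$ is restriction, and it intertwines $\kappa_{B'}$ and $\kappa_B$.

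The ring $B^{1/p}$ is again a finite subalgebra, and $b\mapsto b^p$ identifies it with $F_*B$. So (1.1.1) shows that the image of $\omega_{B^{1/p}}\to\omega_B$ is $\kappa_B(\omega_B)$.

The next lemma is a weak form of a theorem of Blickle, Schwede and Tucker [BST, Theorem 3.2]. We include its short proof.

**1.2. Lemma.** *For every finite subalgebra $B$ there is a finite subalgebra $B'\supset B$ such that the image of $\omega_{B''}\to\omega_B$ is the same for all finite subalgebras $B''\supset B'$.*

*Proof.* Write $I(B')$ for the image of $\omega_{B'}\to\omega_B$. It decreases as $B'$ grows. By 1.1,
$$\kappa_B^e\bigl(I(B')\bigr)=I\bigl(B'^{\,1/p^e}\bigr)\subset I(B').$$
By the first part of (BB), every $B'$ is therefore contained in a finite subalgebra whose image $I$ satisfies $\kappa_B(I)=I$. By the second part, we can choose $B'$ so that $I(B')$ is minimal among the images with this property.

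Let $B''\supset B'$. For large $e$, the submodule $I(B''^{\,1/p^e})$ has the same property, and
$$I(B''^{\,1/p^e})\subset I(B'')\subset I(B').$$
By minimality these three submodules are equal. ∎

**1.3. Proposition.** *Every countable subset of $R^+$ is contained in a perfect $R$-subalgebra $C\subset R^+$ which is projective as an $R$-module.*

*Proof.* Let $y_0,y_1,\dots$ be the given elements. We construct finite subalgebras $R=B_0\subset B_1\subset\cdots$.

Suppose $B_n$ is given. It is finitely presented, so by (HH) the inclusion $B_n\to R^+$ factors through a finite free module $L_n$. Choose $B_{n+1}$ containing $y_n$, the ring $B_n^{1/p}$, the image of $L_n$, and an algebra $B'$ provided by Lemma 1.2 for $B_n$.

The union $C$ of the $B_n$ is perfect. The maps $B_n\to L_n\to B_{n+1}$ show that $C=\varinjlim L_n$.

Since $\omega_R$ is invertible, the inverse system $\operatorname{Hom}_R(B_n,R)$ satisfies the Mittag-Leffler condition. So does the system $L_n^\vee$, which is interleaved with it. Hence so does $\operatorname{Hom}_R(L_n,P)=L_n^\vee\otimes_RP$, for every $R$-module $P$. The telescope resolution
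$$0\to\textstyle\bigoplus L_n\to\bigoplus L_n\to C\to0$$
now gives $\operatorname{Ext}^1_R(C,P)=\varprojlim^1\operatorname{Hom}_R(L_n,P)=0$. ∎

This last step is a standard argument of Raynaud and Gruson. Related Mittag-Leffler properties in characteristic $p$ have been studied by Datta, Epstein and Tucker, and we do not claim Proposition 1.3 as new.

Fix a lift $(A,\varphi)$ of $R$. For $C$ as above, $W(C)$ is an $A$-algebra by 0.2.

**1.4. Lemma.** *Let $C$ be as in Proposition 1.3, and let $w\in W(C)$ be nonzero. There is an $A$-linear map $u\colon W(C)\to A$ with $u(w)\ne0$.*

*Proof.* Dividing by a power of $p$, we may assume that the image $\bar w\in C$ is nonzero. Since $C$ is projective, there is an $R$-linear map $\bar u\colon C\to R$ with $\bar u(\bar w)\ne0$.

The element $p$ is a nonzerodivisor on both $A$ and $W(C)$. Therefore
$$\operatorname{Ext}^1_A(W(C),R)=\operatorname{Ext}^1_R(C,R)=0.$$
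So every $A$-linear map $W(C)\to A/p^n$ lifts to $A/p^{n+1}$. Starting from $\bar u$ and passing to the limit gives $u$. ∎

Let $f\in A$ have nonzero reduction $\bar f$, and let $A'$ be the $p$-adic completion of $A[1/f]$. The map $\varphi$ extends to $A'$ and makes it a lift of $R[1/\bar f]$.

**1.5. Theorem.** *Let $P$ be a finite projective $A[1/p]$-module, let $Q$ be a finite projective $A'[1/p]$-module, and let $\iota\colon P\to Q$ be an injective $A$-linear map. Then the induced map*
$$P\otimes_AW(R^+)\longrightarrow Q\otimes_{A'}W(\Omega)$$
*is injective.*

*Proof.* Choose finitely many $e_i\in P$ and $e_i^*\in P^\vee$ with $\sum e_i^*(\cdot)e_i=\mathrm{id}$. Suppose that $m\neq0$ lies in the kernel, and put $w_i=e_i^*(m)$. After multiplying $m$ by a power of $p$, we have $w_i\in W(R^+)$.

The $w_i$ have countably many digits. So Proposition 1.3 gives a perfect projective algebra $C$ with $w_i\in W(C)$ for all $i$. Some $w_{i_0}$ is nonzero. Choose $u\colon W(C)\to A$ as in Lemma 1.4 with $u(w_{i_0})\neq0$, and put
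$$m_0=(1\otimes u)(m)=\sum u(w_i)e_i\in P.$$
Then $e_{i_0}^*(m_0)=u(w_{i_0})$, so $m_0\neq0$.

Put $C'=C[1/\bar f]$. The natural map $(W(C)/p^n)[1/f]\to W(C')/p^n$ is bijective for $n=1$, and hence for all $n$. So $u$ extends, by localization and completion, to an $A'$-linear map $u'\colon W(C')\to A'$.

By assumption, $\sum\iota(e_i)\otimes w_i$ vanishes in $Q\otimes_{A'}W(\Omega)$. Since $Q$ is projective and $W(C')\subset W(\Omega)$, it already vanishes in $Q\otimes_{A'}W(C')$. Applying $1\otimes u'$ gives $\iota(m_0)=0$. This contradicts the injectivity of $\iota$. ∎

## 2. Minimal slopes

We keep $R$, $A$ and $A'$ as in §1 until the end of 2.3. The first lemma is a global form of de Jong's observation that eigenvectors of highest slope are overconvergent [dJ98, §5].

**2.1. Lemma.** *Let $P\neq0$ be a $\varphi$-module over $A$, and let $c/b$ be the highest slope of $P_\Omega$, with $b>0$. Every $m\in P_\Omega$ with $\Phi^bm=p^cm$ lies in $P\otimes_AW(R^+)$.*

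*Proof.* The map $\Phi$ is bijective on $P\otimes_AW(R_{\rm perf})$. So $\Psi=p^c\Phi^{-b}$ is a $\sigma^{-b}$-linear operator on this module, and also on $P_\Omega$.

Since all slopes are at most $c/b$, some power of $\Psi$ has a basis of eigenvectors in $P_\Omega$ whose eigenvalues are nonnegative powers of $p$. Hence every orbit $\{\Psi^nv\}_{n\geq0}$ is bounded.

Choose $e_i$ and $e_i^*$ as in the proof of Theorem 1.5, and put $a^{(n)}_{ij}=e_i^*(\Psi^ne_j)$. These elements lie in $W(R_{\rm perf})[1/p]$, and they are bounded. By 0.1 there is an integer $h\geq0$ such that
$$p^ha_{ij}^{(n)}\in W(R_{\rm perf})\qquad\text{for all }i,j,n.$$

Put $w_i=e_i^*(m)$. We may assume that $w_i\in W(\Omega)$. The equation $m=\Psi^nm$ reads
$$p^hw_i=\sum_jp^ha^{(n)}_{ij}\,\sigma^{-bn}(w_j).\tag{2.1.1}$$

Fix $l>h$, and put $J=W(R^+)+p^lW(\Omega)$. This is the subring of elements whose first $l$ digits lie in $R^+$, and it is stable under $\sigma^{-1}$. Finitely many elements of $\Omega$ have a common denominator in $R$. So there is a nonzero $g\in R$ with $[g]w_j\in J$ for all $j$.

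By (2.1.1), we get $[g^{1/q^{bn}}]\,p^hw_i\in J$ for every $n$. Thus each of the first $l-h$ digits $x$ of $w_i$ satisfies
$$g\,x^{q^{bn}}\in R^+\qquad\text{for all }n\geq 0.$$

Let $B$ be the normalization of $R$ in $\operatorname{Frac}(R)(x)$. It is a noetherian normal domain. For the valuation $v$ at any height one prime of $B$, we have $v(g)+q^{bn}v(x)\geq0$ for all $n$. Hence $v(x)\ge0$, and so $x\in B$. As $l$ is arbitrary, $w_i\in W(R^+)$. ∎

**2.2. Lemma.** *A finite $A[1/p]$-module $P$ with $\varphi^*P\cong P$ is projective.*

*Proof.* It suffices to show that each Fitting ideal $I$ of $P$ is zero or the unit ideal. We have $\varphi(I)A[1/p]=I$.

Put $I_0=I\cap A$. Then $A/I_0$ has no $p$-torsion. Since $\varphi$ is flat, neither has $A/\varphi(I_0)A$. It follows that $\varphi(I_0)A=I_0$.

The image $\bar I\subset R$ of $I_0$ therefore satisfies $\bar I\subset\bar I^{\,2}$. So $\bar I$ is $0$ or $R$. In the first case $I_0=pI_0$, and $I_0=0$. In the second case $I_0$ contains a unit. ∎

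**2.3. Proposition.** *Let $M$ be a $\varphi$-module over $A$, and let $N$ be a nonzero $\varphi$-submodule of $M\otimes_AA'$. There is a $\varphi$-submodule $\bar N\subset M$ such that*
$$N\subset\bar N\otimes_AA'\qquad\text{and}\qquad\bar N^{\min}=N^{\min}.$$
*Moreover, $\bar N$ is stable under any connection on $M$, possibly with logarithmic poles, for which $N$ is stable.*

*Proof.* Let $M_0$ be the kernel of the restriction map $M^\vee\to N^\vee$. It is stable under $\Phi$, and under the dual connection if there is one.

The quotient $P=M^\vee/M_0$ embeds in $N^\vee$, so it is torsion free. By flatness, $\varphi^*P$ is also torsion free. The map $\varphi^*P\to P$ is a surjection between modules of the same rank, so it is bijective. By Lemma 2.2, $P$ is a $\varphi$-module.

Put $\bar N=P^\vee\subset M$. This is the annihilator of $M_0$. So it is stable under the connection, and $N\subset\bar N\otimes_AA'$.

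The induced map $P_\Omega\to N^\vee_\Omega$ is surjective. We claim that it is injective on $P^{\max}$. Let $c/b$ be the highest slope of $P_\Omega$. If the claim fails, the kernel has a nonzero part of slope $c/b$. It then contains some $m\ne0$ with $\Phi^bm=p^cm$. By Lemma 2.1, $m\in P\otimes_AW(R^+)$. This contradicts Theorem 1.5 applied to $P\hookrightarrow N^\vee$.

Hence $P^{\max}$ maps isomorphically onto $(N^\vee)^{\max}$. Dualizing gives $\bar N^{\min}=N^{\min}$. ∎

Let $M$ be an $F$-isocrystal on $X$, let $U\subset X$ be a dense open set, and let $N\subset M|_U$ be a subobject. The *hull* $\bar N$ is the smallest subobject of $M$ whose restriction to $U$ contains $N$. It exists because $M$ has finite length.

**2.4. Theorem.** *Let $M$ be an object of $F\text{-Isoc}(X)$ or of $\mathbf F(X)$, and let $N$ be a nonzero subobject of $M|_U$. Then*
$$\bar N^{\min}=N^{\min}.$$
*In particular, if $M|_U$ has constant Newton polygon and $N$ is isoclinic of slope $s$, then $N=S_{\le s}(\bar N|_U)$.*

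*Proof.* Suppose first that $M\in F\text{-Isoc}(X)$. Consider all subobjects $N'$ of $M|_{U'}$, for varying dense open sets $U'$, such that
$$N'_\Omega\supset N_\Omega\qquad\text{and}\qquad N'^{\,\min}=N^{\min}.$$
Choose one of maximal rank.

Let $\operatorname{Spec}R\subset X$ be any nonempty affine open set. Choose a lift of $R$ and a nonempty principal open subset contained in $U'$, and apply Proposition 2.3 to $N'$. We obtain a subobject of $M|_{\operatorname{Spec}R}$ which has the two displayed properties and whose generic fibre contains $N'_\Omega$. By maximality, its generic fibre equals $N'_\Omega$.

These subobjects agree on overlaps, since they have the same generic fibre. They glue to a subobject $M'\subset M$. Then
$$N_\Omega\subset\bar N_\Omega\subset M'_\Omega\qquad\text{and}\qquad M'^{\,\min}=N^{\min},$$
which gives the assertion.

Now suppose that a finite extension $L$ acts on $M$ and preserves $N$. For $\alpha\in L^\times$, the subobject $\alpha\bar N$ is the hull of $\alpha N=N$. So the hull in $F\text{-Isoc}(X)$ is stable under $L$. This proves the case of $\mathbf F(X)$. ∎

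**2.5. Corollary.** *Let $M_1$ and $M_2$ be irreducible objects of $F\text{-Isoc}(X)$, or of $\mathbf F(X)$, with constant Newton polygons on $U$. Let $N_i$ be the first nonzero step of the slope filtration of $M_i|_U$. Then $N_i$ is irreducible. If $N_1\cong N_2$, then $M_1\cong M_2$.*

*Proof.* A nonzero subobject of $N_i$ has hull $M_i$. By Theorem 2.4 it equals $N_i$.

Let $N\subset(M_1\oplus M_2)|_U$ be the graph of an isomorphism $N_1\cong N_2$. Its hull surjects onto both $M_1$ and $M_2$. It is not all of $M_1\oplus M_2$, because $(M_1\oplus M_2)^{\min}$ has twice the dimension of $N^{\min}$. So it is the graph of an isomorphism. ∎

## 3. Monodromy groups and the slope filtration

**3.1.** Let $M\in\mathbf F(X)$, and let $U$ be a dense open set on which its Newton polygon is constant. Fix a fibre functor $\xi$ of $\langle M|_U\rangle$ over $\overline{\mathbb Q}_p$. One exists by [De, 6.20], and any two are isomorphic. For $V\in\langle M\rangle$, we abbreviate $\xi(V|_U)$ to $\xi(V)$.

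Let $G$ and $H$ be the Tannaka groups of $\langle M\rangle$ and $\langle M|_U\rangle$. Thus
$$H\subset G\subset\mathrm{GL}(\xi(M))$$
are closed subgroups [DM, 2.21]. Let $P\subset G$ be the subgroup which preserves every $\xi(S_{\le s}(M|_U))$.

The group $P$ preserves $\xi(S_{\le s}(V|_U))$ for every $V\in\langle M\rangle$. For sums of tensor products of $M$ and $M^\vee$, this holds because the slope filtration is the tensor filtration. It passes to subquotients in $\langle M\rangle$, because they are $G$-equivariant and carry the induced filtration.

**3.2. Theorem.** *We have $H=P$.*

*Proof.* The steps of the slope filtration are subobjects of $M|_U$, so $H\subset P$.

By Chevalley's theorem, $H$ is the stabilizer in $G$ of a line in $\xi(V)$, for some $V\in\langle M\rangle$. This line is $\xi(N)$ for a subobject $N\subset V|_U$ of rank one. Having rank one, $N$ is isoclinic, say of slope $s$.

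The hull $\bar N\subset V$ belongs to $\langle M\rangle$. By Theorem 2.4, $N=S_{\le s}(\bar N|_U)$. By 3.1, the group $P$ preserves $\xi(N)$. Hence $P\subset H$. ∎

**3.3.** Put $\operatorname{gr}M=\bigoplus_s\operatorname{gr}_s(M|_U)$. Choose $b>0$ such that all slopes of $M|_U$ lie in $\frac1b\mathbb Z$.

The functor $\xi\circ\operatorname{gr}$ is a second fibre functor of $\langle M|_U\rangle$, so it is isomorphic to $\xi$. An isomorphism gives a tensor grading $\xi(V)=\bigoplus_s\xi(V)_s$. By functoriality, this grading splits the slope filtration.

Let $\nu\colon\mathbb G_m\to H$ act on $\xi(V)_s$ by $t^{bs}$, and let $C$ be the centralizer of $\nu$ in $G$. Then $P$ consists of those $g\in G$ for which
$$\bar g=\lim_{t\to\infty}\nu(t)\,g\,\nu(t)^{-1}$$
exists. Identify $\xi(M)$ with $\xi(\operatorname{gr}M)$ by the splitting. Then $\bar g$ is the map induced by $g$ on the associated graded space. The homomorphism $g\mapsto\bar g$ maps $P$ to $C$, and it is the identity on $C$.

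**3.4. Corollary.**

1. *The monodromy group of $\operatorname{gr}M$ is $C$.*
2. *The group $C$ meets every connected component of $G$.*
3. *If $M$ is semisimple, then $H^\circ$ is a parabolic subgroup of $G^\circ$, and $\operatorname{gr}M$ is semisimple.*

*Proof.* (1) The monodromy group of $\operatorname{gr}M$ is the image of $H$ under $h\mapsto\bar h$. Since $H=P$, this image is $C$.

(2) Let $V\in\langle M\rangle$ correspond to the regular representation of $\pi_0(G)$. The cocharacter $\nu$ acts trivially on it, so $V|_U$ is isoclinic of slope $0$. By Theorem 2.4, every subobject of $V|_U$ is the restriction of its hull. Thus every $H$-stable subspace of $\xi(V)$ is $G$-stable.

Apply this to the span of the image of $H$ in the group algebra of $\pi_0(G)$. It shows that $H\to\pi_0(G)$ is surjective. Finally, $h$ and $\bar h$ lie in the same component of $G$.

(3) If $M$ is semisimple, then $G^\circ$ is reductive. So $P^\circ$ is the parabolic subgroup defined by $\nu$, and $C^\circ$ is a Levi subgroup of it. In particular $C^\circ$ is reductive, and we conclude by (1). ∎

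## 4. Chebotarev density

In this section $k=\mathbb F_q$ and $\dim X\geq1$. We keep the notation of §3.

**4.1.** Let $x$ be a closed point of $X$. Choose a $\mathbb Q_q$-embedding of $W(k(x))[1/p]$ into $\overline{\mathbb Q}_p$. The fibre at $x$ is then a fibre functor, and $\Phi^{\deg x}$ is a tensor automorphism of it. Comparing with $\xi$, we get a conjugacy class
$$\mathrm{Frob}_x\subset G(\overline{\mathbb Q}_p),$$
which does not depend on the choices.

Densities are Dirichlet densities on the set of closed points, and $\bar\delta$ denotes upper density. The closed points of a proper closed subset have density zero. We use the classical Chebotarev theorem for finite quotients of $\pi_1(U)$ [Se, Theorem 7].

**4.2. Theorem.** *Let $Z\subset G$ be a closed subset stable under conjugation, and suppose that it contains exactly $e$ connected components of $G$. Then the set of closed points $x$ with $\mathrm{Frob}_x\subset Z$ has density $e/\#\pi_0(G)$.*

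*Proof.* We may discard the points outside $U$.

*Step 1: Frobenius elements of $\operatorname{gr}M$.* Choose $\varpi\in\overline{\mathbb Q}_p$ with $\varpi^b=p$. Every object of $\langle\operatorname{gr}M\rangle$ is the direct sum of its isoclinic parts. Multiplying $\Phi$ by $\varpi^{-bs}$ on the part of slope $s$ defines an exact tensor functor to unit-root $F$-isocrystals.

Unit-root $F$-isocrystals on $U$ are equivalent to continuous representations of $\pi_1(U)$, compatibly with tensor products and with restriction to points [Cr87]. The underlying vector space of the representation is a fibre functor of $\langle\operatorname{gr}M\rangle$, which we identify with $\xi$. By Corollary 3.4(1) we obtain a continuous homomorphism
$$\rho\colon\pi_1(U)\to C(\overline{\mathbb Q}_p).$$
Its image $\Gamma$ is a profinite group of matrices with entries in a finite extension of $\mathbb Q_p$. The Frobenius class of $\operatorname{gr}M$ at $x$ is the conjugacy class in $C$ of
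$$c_x=\rho(\mathrm{Fr}_x)\,\nu(\varpi)^{\deg x},$$
where $\mathrm{Fr}_x$ is a geometric Frobenius element.

The subgroup $\Gamma\cdot\nu(\mathbb G_m)$ is Zariski dense in $C$. Indeed, consider a subspace of a representation of $C$ which is stable under $\Gamma$ and $\nu$. It is a graded subrepresentation of $\pi_1(U)$, so it comes from a subobject and is stable under $C$. Density now follows from Chevalley's theorem.

In particular, $\Gamma\to\pi_0(C)$ is surjective. By Corollary 3.4(2), so is $\Gamma\to\pi_0(G)$.

*Step 2: reduction to nowhere dense $Z$.* Let $h\in H$ be a Frobenius element of $M|_U$ at $x$. Then $h\in\mathrm{Frob}_x$, and $\bar h$ is conjugate in $C$ to $c_x$. Since $\bar h$ is a limit of conjugates of $h$, we have
$$\mathrm{Frob}_x\subset Z\ \Longrightarrow\ c_x\in Z\cap C.\tag{4.2.1}$$
Moreover, $h$ and $\rho(\mathrm{Fr}_x)$ have conjugate images in $\pi_0(G)$.

Write $Z=Z_1\sqcup Z_2$, where $Z_1$ is the union of the $e$ components. Both parts are closed and stable under conjugation. By the classical Chebotarev theorem, the points with $\mathrm{Frob}_x\subset Z_1$ have density $e/\#\pi_0(G)$. So we may assume that $Z$ is nowhere dense, and we must prove that the density is zero.

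*Step 3: $Z\cap C$ is nowhere dense in $C$.* Let $C_1$ be a component of $C$, and let $c\in C_1$. The space $\operatorname{Lie}G/\operatorname{Lie}C$ is a sum of nonzero weight spaces for $\nu$, and each of them is stable under $c$. So for all but finitely many $t$, the operator $\operatorname{Ad}(c\nu(t))-1$ is invertible on it.

For such $t$, the map $G\times C_1\to G$ given by $(g,c')\mapsto gc'g^{-1}$ has surjective differential at $(1,c\nu(t))$. Its image therefore contains a nonempty open subset of $G$. Since $Z$ is nowhere dense and stable under conjugation, $C_1\not\subset Z$.

*Step 4: removing the factor $\nu(\varpi)^{\deg x}$.* Choose a regular function $f$ on $C$ which vanishes on $Z\cap C$ and is nonzero on every component. Expand it as a finite sum
$$f(c\,\nu(t))=\sum_jf_j(c)\,t^j.$$
Then $f_j(c\nu(t))=t^jf_j(c)$. On each component of $C$, let $\phi$ be the nonzero coefficient $f_j$ of lowest index. Thus $\phi$ is a regular function, nonzero on every component, and its zero set is stable under multiplication by $\nu(\mathbb G_m)$.

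Let $\beta>0$ bound all the $|f_j|$ on the compact set $\Gamma$. Suppose that $\gamma\in\Gamma$ and $n\geq 0$ satisfy $\gamma\,\nu(\varpi)^n\in Z$. The ultrametric inequality then gives $|\phi(\gamma)|\le\beta|\varpi|^n$. Put
$$E_n=\{\gamma\in\Gamma:\ |\phi(\gamma)|\le\beta|\varpi|^n\}.$$
This set is open and closed in $\Gamma$, so it is a union of cosets of an open normal subgroup.

Suppose that $\mathrm{Frob}_x\subset Z$ and $\deg x\geq n$. By (4.2.1), and because $\nu$ is central in $C$, the whole $\Gamma$-conjugacy class of $\rho(\mathrm{Fr}_x)$ lies in $E_n$. Only finitely many points have degree less than $n$. So the classical Chebotarev theorem gives
$$\bar\delta\{x:\mathrm{Frob}_x\subset Z\}\le\mu(E_n),$$
where $\mu$ is the Haar probability measure on $\Gamma$. As $n\to\infty$, the right side tends to $\mu(\Gamma\cap\{\phi=0\})$.

*Step 5: this measure is zero.* Suppose it is not. By the noetherian property, there is a minimal Zariski closed subset $Y\subset\{\phi=0\}$ with $\mu(\Gamma\cap Y)>0$.

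Let $\gamma\in\Gamma$ satisfy $\gamma Y\ne Y$. Then $Y\cap\gamma Y$ is a proper closed subset of $Y$, so it meets $\Gamma$ in a set of measure zero. The distinct translates of $Y$ thus have the same positive measure and are disjoint up to null sets. Hence there are only finitely many of them, and the stabilizer $\Gamma'\subset\Gamma$ of $Y$ has finite index.

Take $y\in\Gamma\cap Y$. Then $\phi$ vanishes on $\Gamma'\nu(\mathbb G_m)\,y$. By Step 1, the Zariski closure of $\Gamma'\nu(\mathbb G_m)$ has finite index in $C$, so it contains $C^\circ$. Hence $\phi$ vanishes on the component $C^\circ y$. This is a contradiction. ∎

**4.3. Corollary (the conjectures of Hartl and Pál).** *Let $S$ be a set of closed points of $X$. The Zariski closure of $\bigcup_{x\in S}\mathrm{Frob}_x$ contains at least $\bar\delta(S)\cdot\#\pi_0(G)$ connected components of $G$. In particular, it is all of $G$ if $\bar\delta(S)=1$, and it contains a component if $\bar\delta(S)>0$.*

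*Proof.* Apply Theorem 4.2 to this closure. ∎

The next corollary follows by the argument which Rajan used for $\ell$-adic representations [Ra].

**4.4. Corollary.** *Let $M_1,M_2\in\mathbf F(X)$ have rank $r\geq1$. Suppose that their Frobenius traces agree on a set $S$ with $\bar\delta(S)>1-1/(2r^2)$. Then their semisimplifications are isomorphic.*

*Proof.* We may assume that $M_1$ and $M_2$ are semisimple. Let $G$ be the monodromy group of $M_1\oplus M_2$, and let $\chi_1,\chi_2$ be the two characters. By Corollary 4.3, $\chi_1=\chi_2$ on more than a proportion $1-1/(2r^2)$ of the components of $G$.

Identify $\overline{\mathbb Q}_p$ with $\mathbb C$. Since $G^\circ$ is reductive, a maximal compact subgroup of $G(\mathbb C)$ is Zariski dense, and its Haar probability measure gives equal mass to the components of $G$. Integrating over this subgroup, we find
$$\int|\chi_1-\chi_2|^2<4r^2\cdot\frac1{2r^2}=2.$$
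For non-isomorphic representations of the same dimension, the integral is at least $2$ by the orthogonality relations. ∎

## 5. Complementary results

The field $k$ is again an arbitrary perfect field containing $\mathbb F_q$. Nothing in this section is used in §§1–4.

### Crew's monodromy groups

**5.1.** Let $M\in F\text{-Isoc}(X)$ have constant Newton polygon on a dense open set $U$, and let $x\in U(k)$. Forgetting the Frobenius structure, we get convergent isocrystals on $X$ and on $U$. Let
$$H'\subset G'\subset\mathrm{GL}(M_x)$$
be their Tannaka groups over $K$, as in [Cr92], with $G'$ attached to $X$ and $H'$ attached to $U$.

**Theorem.** *The group $H'$ is the stabilizer in $G'$ of the slope filtration of $M_x$.*

*Proof.* Clearly $H'$ preserves the filtration. For the converse we may assume that $H'\neq\mathrm{GL}(M_x)$. Regard $M_x$ also as a constant $F$-isocrystal on $X$, and put
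$$T=\bigoplus_{j\le n}\operatorname{Sym}^j(M^\vee\otimes M_x).$$
The fibre $T_x$ is the space of polynomial functions of degree at most $n$ on $\operatorname{End}(M_x)$. The group $G'$ acts on it by $(gf)(h)=f(g^{-1}h)$. Evaluation at the identity is a map $\epsilon\colon T_x\to K$ which commutes with Frobenius.

Let $I\subset T_x$ be the space of functions vanishing on $H'$. Take $n$ so large that $I$ generates the ideal of $H'$ in $\mathrm{GL}(M_x)$. The space $I$ is the largest subrepresentation of $H'$ contained in $\ker\epsilon$. So it is the fibre of the largest subisocrystal $\mathcal I\subset T|_U$ with $\mathcal I_x\subset\ker\epsilon$.

The image of $F^*\mathcal I$ under the Frobenius structure also has its fibre in $\ker\epsilon$, and it has the same rank as $\mathcal I$. It therefore equals $\mathcal I$. Thus $\mathcal I$ is a sub-$F$-isocrystal.

Put $m=\dim I$ and $N=\bigwedge^m\mathcal I$. This is a subobject of $\bigwedge^mT|_U$ of rank one, say of slope $s$. Let $\bar N\subset\bigwedge^mT$ be its hull. By Theorem 2.4,
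$$N_x=\bar N_x\cap S_{\le s}\bigl(\textstyle\bigwedge^mT|_U\bigr)_x.$$

Let $g\in G'(\overline K)$ preserve the slope filtration of $M_x$. It preserves $\bar N_x$, because $\bar N$ is a subisocrystal on $X$. It acts trivially on the constant factors, so it also preserves the slope filtration of $\bigwedge^mT_x$. Hence it preserves $N_x$, and therefore $I$. It follows that $f(g^{-1})=0$ for every $f\in I$, so $g\in H'(\overline K)$. ∎

### Partially overconvergent F-isocrystals

**5.2.** Let $X$ be a dense open subset of a $k$-variety $Y$. We write $F\text{-Isoc}(X,Y)$ for the category of $F$-isocrystals on $X$ which are overconvergent along $Y\setminus X$. For $Y=X$ this is $F\text{-Isoc}(X)$, and for proper $Y$ it is the overconvergent category. We use three known results.

**(a)** *Semistable reduction* ([Ke11, Theorem 2.4.4]; see also [Ke22, §7]). Let $M\in F\text{-Isoc}(X,Y)$. There is a proper, surjective, generically finite étale map $f\colon Y'\to Y$, with $Y'$ smooth and connected, having the following properties. The complement of $X'=f^{-1}(X)$ is a strict normal crossings divisor, and $f^*M$ extends to a locally free convergent logarithmic $F$-isocrystal on $Y'$.

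**(b)** *Direct images* ([Ts02, §5.1], together with [Be, 2.3.5]). Let $f\colon Y'\to Y$ be proper, and finite étale over a dense open set $X_0\subset X$. Then
$$f^*\colon F\text{-Isoc}(X_0,Y)\to F\text{-Isoc}(f^{-1}(X_0),Y')$$
has a right adjoint $f_*$, compatible with restriction to the convergent categories.

**(c)** *Extension of subobjects* [Ke07, Proposition 5.3.1]. Let $X_0\subset X$ be a dense open set. Every subisocrystal of the restriction of $M$ to the pair $(X_0,Y)$ comes from a subisocrystal of $M$ on $(X,Y)$.

**5.3. Theorem.** *Let $M\in F\text{-Isoc}(X,Y)$, and let $N\neq0$ be a subobject of the restriction of $M$ to $F\text{-Isoc}(U)$, where $U\subset X$ is a dense open set. Then the hull $\bar N$ of $N$ in $F\text{-Isoc}(X,Y)$ satisfies $\bar N^{\min}=N^{\min}$.*

*Proof.* Take $f$ as in (a), and embed the function field of $Y'$ in $\Omega$.

Cover $Y'$ by affine open sets with étale coordinates $t_i$ adapted to the boundary, and take lifts with $\varphi(t_i)=t_i^q$. On each of them, the extension of $f^*M$ is a $\varphi$-module with a logarithmic connection. Proposition 2.3 applies to it. So the proof of Theorem 2.4 produces a subobject of the logarithmic extension whose generic fibre contains $N_\Omega$ and has lowest part $N^{\min}$. Let $M'\subset f^*M$ be its restriction to the pair $(X',Y')$.

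Choose a dense open set $X_0\subset U$ over which $f$ is finite étale. Using (b), define an object of $F\text{-Isoc}(X_0,Y)$ by
$$M_1=\ker\bigl(M\to f_*(f^*M/M')\bigr).$$
By adjunction, $f^*M_1\subset M'$. Since $f^*N\subset M'$ over $X_0$, adjunction also shows that the convergent restriction of $M_1$ contains $N|_{X_0}$.

By (c), $M_1$ extends to a subisocrystal of $M$ on $(X,Y)$. This extension is stable under Frobenius, as can be checked on $X_0$. We obtain
$$N_\Omega\subset\bar N_\Omega\subset(M_1)_\Omega\subset M'_\Omega.$$
Since $M'^{\,\min}=N^{\min}$, the assertion follows. ∎

**5.4.** The hull is stable under a field of coefficients, as in the proof of Theorem 2.4. After Theorem 2.4, our arguments used only that theorem, the Tannakian formalism on $X$, and properties of convergent $F$-isocrystals on $U$. We may therefore replace Theorem 2.4 by Theorem 5.3, which gives the following.

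**Corollary.** *Corollary 2.5, Theorems 3.2, 4.2 and 5.1, and Corollaries 3.4, 4.3 and 4.4 hold for $F$-isocrystals on any pair $(X,Y)$. Here $G$ and $G'$ are formed on the pair, while $H$ and $H'$ are formed in the convergent categories on $U$.*

For proper $Y$, the statements corresponding to Corollary 2.5 and Theorem 5.1 are the minimal slope and parabolicity theorems of [Ts23] and [DA23]. We have thus obtained another proof of them from semistable reduction.
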